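\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{ex}{Example}[section]
\newtheorem{rem}{Remark}[section]

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\n{{\mathfrak n}}
\def\s{{\mathfrak s}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fl{{\mathfrak l}}
\def\fq{{\mathfrak q}}
\def\fu{{\mathfrak u}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}

\title{Oscillations of approximate isomorphisms of geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

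\begin{document}

\begin{abstract}
The isomorphisms between two $G$-structures are the solutions of a nonlinear overdetermined system, which in adapted frames reads $Du\in G$. In this article we determine, for every connected real algebraic group $G\subset GL(n,\R)$, of finite or of infinite type, how bounded sequences of approximate solutions of this system can oscillate. We prove that a homogeneous gradient Young measure with compact support in $G$ has its barycentre in $G$, and that it is concentrated on one coset of the subgroup generated by the rank one elements of the Lie algebra. In particular, every such group is a quasiconvex set of matrices. It follows that a uniformly bi-Lipschitz limit of approximate isomorphisms of arbitrary continuous $G$-structures is an isomorphism. Likewise, if the pullbacks of an arbitrary continuous tensor field by a convergent, uniformly bi-Lipschitz sequence of diffeomorphisms converge uniformly, then they converge to the pullback by the limit map.
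\end{abstract}

\maketitle

\section{Introduction}

An overdetermined system of finite type can be prolonged to a first order system in closed form, and one may ask how much of the resulting rigidity survives if the equations hold only approximately, or if the system is not of finite type. For semi-linear systems an explicit prolongation procedure was found by Branson, \v Cap, Eastwood and Gover \cite{BCEG}, and Neusser \cite{Neusser} extended it to regular infinitesimal flag manifolds. One of the basic examples there is the equation for the infinitesimal automorphisms of the geometric structure. Behind it stands the nonlinear equation for the isomorphisms. For structures with structure group $G\subset GL(V)$ this equation has, in adapted frames, the form
\begin{equation}\label{eq}
Du\in G.
\end{equation}
Prolongation proceeds by differentiating the equation. It therefore gives no direct information about maps $u_k$ for which merely $\dist(Du_k,G)\to 0$. The differentials of such maps may oscillate on finer and finer scales, and since $G$ is not convex, there is no evident reason for a limit of the $u_k$ to solve (\ref{eq}).

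For a general set of matrices in place of $G$ it need not. Oscillations between two matrices whose difference has rank one are always possible. Tartar conjectured that there are no oscillations in the absence of such pairs, but this already fails for a set of four diagonal $2\times2$ matrices, see \cite{Mnotes}. It holds for connected sets of $2\times 2$ matrices by a theorem of \v Sver\'ak \cite{Sverak}, and the planar case was clarified by Faraco and Sz\'ekelyhidi \cite{FS}. In higher dimensions the known results on (\ref{eq}) concern particular groups. Reshetnyak \cite{Resh} treated the rotation group and the conformal group; see \cite{FJM} for a quantitative version and \cite{KMS} for Riemannian manifolds. Groups such as $SL(V)$ and $Sp(V)$, which are defined by affine relations between minors, are stable under limits because minors are weakly continuous. Product structures were studied by Kleiner, M\"uller, Sz\'ekelyhidi and Xie \cite{KMSX}.

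Our aim is to settle the question for all connected algebraic groups at once. Let $R(G)\subset G$ be the normal subgroup generated by the elements of rank one in the Lie algebra of $G$. Suppose that the maps $u_k$ are uniformly Lipschitz and converge to $u$, and that $Du_k$ approaches a compact subset of $G$ in measure. We will show that then
$$Du\in G\quad\textrm{almost everywhere,}\qquad\textrm{and}\qquad Du_k\to Du\quad\textrm{in measure modulo } R(G).$$
The precise statement is Theorem \ref{main}. The subgroup $R(G)$ is optimal, and neither connectedness nor algebraicity can be dropped. No assumption of finite type, ellipticity or reductivity is made.

Since the theorem is a statement at a single point, it applies to curved structures as well as to flat ones. It shows that uniformly bi-Lipschitz limits of approximate isomorphisms are isomorphisms for all continuous $G$-structures, in particular for filtered manifolds with a reduction of the graded frame bundle, and it gives a corresponding result for arbitrary tensor fields. For exact automorphisms of some special structures closedness is known even without bounds on the derivatives. This is the Eliashberg--Gromov theorem in the symplectic case \cite{Eliashberg,Gromov}; see \cite{MS} for contact structures, \cite{Joks} for Poisson structures and \cite{FM} for parabolic geometries. We do need the bounds, so our theorem does not contain these results.

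Having collected the necessary facts about Young measures and linear groups in Sections \ref{young} and \ref{groups}, we prove the theorem in Section \ref{proof} along a composition series of $V$. An irreducible group is first enlarged to the stabiliser of its invariant convex cones of differential forms. For this larger group a prolongation argument can be carried out with Lipschitz solutions, and it shows that only four classical groups admit oscillations. We then show that oscillations in different composition factors cannot be coupled. Finally we determine the unipotent radical of the smallest group that carries a given oscillation. The article ends with the geometric applications and a discussion of the hypotheses.

\section{Gradient Young measures}\label{young}

In this section we recall the language of Young measures, for which we refer to \cite{Mnotes}, and we prove three lemmas about them. Throughout, $V$ is a real vector space of dimension $n$ with an auxiliary inner product. For $g\in\End(V)$ we write $g^*$ for the induced endomorphism of $\Lambda V^*=\bigoplus_{p=0}^n\Lambda^pV^*$. Its matrix entries are the minors of $g$. The mean of a periodic function is denoted by $\langle\,\cdot\,\rangle$.

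\subsection{Gradient measures}

A continuous function $\Phi:\End(V)\to\R$ is \textit{quasiconvex}, if $\langle\Phi(A+Du)\rangle\geq\Phi(A)$ for all $A$ and all periodic Lipschitz maps $u:V\to V$. This does not depend on the lattice of periods.

\begin{defin}
A \textit{gradient measure} is a compactly supported probability measure $\mu$ on $\End(V)$ such that $\int\Phi\,d\mu\geq\Phi(A)$ for all quasiconvex $\Phi$, where $A=\int g\,d\mu(g)$ is the \textit{barycentre} of $\mu$. It is \textit{trivial}, if it is a Dirac measure.
\end{defin}

These are the homogeneous gradient Young measures, by the following theorem of Kinderlehrer and Pedregal \cite{KP}, see also \cite[Section 4]{Mnotes}.

\begin{thm}\label{KP}~
\begin{enumerate}
\item Let $\Omega\subset V$ be open and bounded, and let $u_k:\Omega\to V$ be uniformly Lipschitz maps converging uniformly to $u$. After passing to a subsequence, there are gradient measures $\mu_x$ with barycentre $Du(x)$, defined for almost all $x$, such that
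$$\int_\Omega\Phi(x,Du_k(x))\,dx\to\int_\Omega\int\Phi(x,g)\,d\mu_x(g)\,dx$$
for every bounded function $\Phi$ which is measurable in $x$ and continuous in $g$.
\item For a gradient measure $\mu$ with barycentre $A$ there are periodic, uniformly Lipschitz maps $u_k\to0$ such that the distribution of $w_k=A+Du_k$ converges weakly to $\mu$.
\end{enumerate}
\end{thm}

We call $(w_k)$ a \textit{generating sequence} of $\mu$.

\begin{lem}\label{ops}
Let $\mu$ be a gradient measure with barycentre $A$.
\begin{enumerate}
\item $\int g^*d\mu(g)=A^*$.
\item The image of $\mu$ under $g\mapsto PgQ$ is a gradient measure for all $P,Q\in GL(V)$.
\item If $V=E\oplus E'$, then the distribution of the diagonal block of $g$ in $\End(E)$ is a gradient measure.
\item If $\supp\mu$ consists of block triangular matrices for a decomposition $V=E_1\oplus...\oplus E_m$, then the distribution of the block diagonal part of $g$ is a gradient measure.
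\end{enumerate}
\end{lem}

\begin{proof}
A minor and its negative are quasiconvex, which gives (1). A quasiconvex function of $PgQ$ is quasiconvex in $g$ by a change of variables, and a quasiconvex function of a diagonal block is quasiconvex in $g$ by Fubini's theorem. This gives (2) and (3). For (4) conjugate by the map which is multiplication by $t^i$ on $E_i$, and let $t$ tend to $0$ or to $\infty$, so that the off-diagonal blocks tend to zero. The defining inequalities pass to the limit.
\end{proof}

\subsection{Waves}

Let us call $W\in\End(\Lambda V^*)$ a \textit{wave}, if its image is contained in $\xi\wedge\Lambda V^*$ for some nonzero $\xi\in V^*$. The waves form a closed cone. The next lemma is the standard Plancherel argument of compensated compactness \cite{Tartar}.

\begin{lem}\label{wave}
For a gradient measure $\mu$, the linear span of $\{g^*-h^*: g,h\in\supp\mu\}$ is spanned by waves. In particular, $\mu$ is trivial if it is supported in a linear subspace of $\End(V)$ without elements of rank one.
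\end{lem}

\begin{proof}
Denote the span by $\mathcal W$. By Lemma \ref{ops} it is also the span of all $g^*-A^*$ with $g\in\supp\mu$. Let $\ell$ be a linear functional which vanishes on the waves in $\mathcal W$. By compactness and homogeneity, for each $\epsilon>0$ there is a constant $C_\epsilon$ with
$$|\ell(W)|^2\leq\epsilon|W|^2+C_\epsilon\dist(W,\mathcal W)^2\quad\textrm{ for all waves } W.$$
If $(w_k)$ is a generating sequence and $\alpha\in\Lambda V^*$, then $w_k^*\alpha$ is a closed form with mean $A^*\alpha$. Hence the real and imaginary parts of the Fourier coefficients of $w_k^*-A^*$ are waves. Summing over the frequencies and letting $k\to\infty$, we get
$$\int|\ell(g^*-A^*)|^2d\mu\leq\epsilon\int|g^*-A^*|^2d\mu.$$
So $\ell$ vanishes on $\mathcal W$. The last assertion follows, since a wave in $\mathcal W$ acts on $V^*$ with rank at most one.
\end{proof}

\subsection{Measures on block diagonal matrices}

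The following two lemmas say that certain relations between different diagonal blocks prevent these blocks from oscillating.

\begin{lem}\label{link}
Let $\mu$ be a gradient measure supported on block diagonal matrices $(a,b)$ with $a,b\in GL^+(r,\R)$ and $r\geq2$. Suppose that $b$ is a positive multiple of $a$ throughout $\supp\mu$, or that $b$ is a positive multiple of $(a^t)^{-1}$ throughout $\supp\mu$. Then $a$ is constant on $\supp\mu$.
\end{lem}

\begin{proof}
Let $b'$ be $b$ in the first case and the cofactor matrix of $b$ in the second. Then $b'=\lambda a$ for a positive continuous function $\lambda$ on $\supp\mu$. The product of an entry of $a$ and an entry of $b'$ is, up to sign, a minor of $(a,b)$. By Lemma \ref{ops} the positive semidefinite symmetric tensor $\int\lambda\,a\otimes a\,d\mu$ is therefore decomposable. Hence $a$ stays in one line of the space of matrices. This line contains no matrix of rank one, and Lemma \ref{wave} applies to the distribution of $a$.
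\end{proof}

For the second lemma we use the method by which S. M\"uller proved that rank one convexity implies quasiconvexity on diagonal $2\times2$ matrices \cite{Mdiag}. It was extended to all dimensions in \cite{LMM} and to triangular $2\times 2$ matrices in \cite{HKL}. For $\varepsilon\in\{0,1\}^n\setminus\{0\}$ let $P^\varepsilon$ be the orthogonal projection of $L^2(\R^n)$ onto the span of the Haar functions of type $\varepsilon$. On its dyadic cube such a function depends exactly on the coordinates $x_j$ with $\varepsilon_j=1$. The $P^\varepsilon$ are bounded on $L^p$ for $1<p<\infty$, and the main estimate of \cite{LMM} states that
\begin{equation}\label{haar}
\|P^\varepsilon h\|_2\leq C\|h\|_2^{1/2}\|\mathcal R_jh\|_2^{1/2}\quad\textrm{ if }\varepsilon_j=1,
\end{equation}
where $\mathcal R_j$ is the $j$-th Riesz transform.

\begin{lem}\label{dets}
Let $\mu$ be a gradient measure supported in $GL^+(E_1)\times...\times GL^+(E_m)$, and let $d_i$ be the determinant of the $i$-th block. If $\prod_i d_i^{\,a_i}=1$ on $\supp\mu$ for real numbers $a_i$, then $d_i$ is constant on $\supp\mu$ whenever $a_i\neq0$.
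\end{lem}

\begin{proof}
Set $\bar d_i=\int d_i\,d\mu$. We first show that
\begin{equation}\label{product}
\int\prod_i\varphi_i(d_i)\,d\mu\geq\prod_i\varphi_i(\bar d_i)
\end{equation}
for all nonnegative convex Lipschitz functions $\varphi_i$ on $\R$. Choose coordinates adapted to the blocks and a generating sequence $(w_k)$ whose period cell is the unit cube $Q$. Let $\chi$ be a cutoff function equal to $1$ on $Q$, and put $h_{i,k}=\chi\cdot(d_i(w_k)-\bar d_i)$. These functions are uniformly bounded and tend weakly to zero.

The pullback by $w_k$ of the volume form of $E_i$ is closed. One of its components is $d_i(w_k)$. The others involve an off-diagonal block and tend to zero in $L^2(Q)$. If $x_j$ is not a coordinate of $E_i$, it follows that $\partial_jh_{i,k}\to0$ in $H^{-1}$, and hence $\mathcal R_jh_{i,k}\to0$ in $L^2$. Put $y_{i,k}=\bar d_i+\sum P^\varepsilon h_{i,k}$, where the sum runs over those $\varepsilon$ which are supported in the coordinates of $E_i$. By (\ref{haar}) and interpolation, $y_{i,k}-d_i(w_k)\to0$ in $L^p(Q)$ for all $p<\infty$.

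Now consider the averages of the $y_{i,k}$ over the dyadic cubes of successive generations in $Q$. On a given cube, the increments to the next generation have mean zero, and for different $i$ they depend on disjoint sets of coordinates. By Fubini's theorem and Jensen's inequality, the integral of $\prod_i\varphi_i$ evaluated on these averages does not decrease from one generation to the next. Thus $\int_Q\prod_i\varphi_i(y_{i,k})\geq\prod_i\varphi_i(\int_Qy_{i,k})$, and (\ref{product}) follows as $k\to\infty$.

Let $J\subset(0,\infty)$ be a compact interval containing the values of all $d_i$ on $\supp\mu$. A smooth positive convex function on $J$ extends to a function allowed in (\ref{product}). Rescale the exponents so that $|a_i|>1$ whenever $a_i\neq0$. Then we may take $\varphi_i(t)=t^{a_i}$ for all $i$, and also $\varphi_i(t)=t^{-a_i}$ for all $i$. This gives $\prod_i\bar d_i^{\,a_i}=1$. If $a_j\neq0$, we may further replace $t^{a_j}$ by $t^{a_j}-\delta(t-\bar d_j)^2$ for a small $\delta>0$, and we obtain
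$$1-\delta\int(d_j-\bar d_j)^2\prod_{i\neq j}d_i^{\,a_i}\,d\mu\geq1.$$
Hence $d_j=\bar d_j$ on $\supp\mu$.
\end{proof}

\section{Linear groups and their prolongations}\label{groups}

In this section we fix our conventions on linear groups, state the two classification theorems that we need, and introduce an enlargement of a linear group which is adapted to Lipschitz maps.

\subsection{Algebraic groups and elements of rank one}

By a \textit{connected algebraic group} we mean the identity component, in the Euclidean topology, of a real algebraic subgroup of $GL(V)$.

\begin{defin}
For a connected algebraic group $G$ with Lie algebra $\g$, we denote by $R(G)$ the connected subgroup whose Lie algebra is generated by the elements of rank one in $\g$.
\end{defin}

Clearly $R(G)$ is normal in $G$. An endomorphism of rank one is nilpotent or a multiple of a projection, so it spans an algebraic Lie algebra. Therefore $R(G)$ is again a connected algebraic group, and in particular it is closed.

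We will use the Levi decomposition $H=L\ltimes\exp(\fu)$ of a connected algebraic group $H$, see \cite{Mostow}. Given a composition series of the $H$-module $V$, there is an $L$-invariant splitting $V=E_1\oplus...\oplus E_m$ of it. The group $H$ is then block triangular, $L$ is the group of its block diagonal parts, and $\fu$ consists of the strictly block triangular elements of $\h$.

\subsection{Prolongation}

The $k$-th \textit{prolongation} of a subalgebra $\g\subset\End(V)$ is
$$\g^{(k)}=(S^kV^*\otimes\g)\cap(S^{k+1}V^*\otimes V),$$
and $\g$ is \textit{of finite type}, if $\g^{(k)}=0$ for some $k$. In this case the linear system $DY\in\g$ for a vector field $Y$ prolongs to the closed system $D^{k+1}Y=0$. So its solutions are polynomials of degree at most $k$. If $v\otimes\xi\in\g$, then $\xi^{k+1}\otimes v\in\g^{(k)}$ for all $k$. Hence an algebra of finite type contains no element of rank one.

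The first of the following theorems goes back to \'E. Cartan, see \cite{KN}. For the second see \cite[Theorem 11.6]{Katz}.

\begin{thm}\label{Cartan}
An absolutely irreducible subalgebra of $\End(V)$ which is not of finite type equals $\mathfrak{gl}(V)$, $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or $\mathfrak{csp}(V)=\R\oplus\mathfrak{sp}(V)$, in the last two cases for some symplectic form on $V$.
\end{thm}

\begin{thm}\label{Katz}
Let $n\geq2$. A semisimple subalgebra of $\mathfrak{sl}(n,\C)$ which contains a nilpotent element with a single Jordan block is $\mathfrak{sl}(n,\C)$, or $\mathfrak{sp}(n,\C)$ with $n$ even, or $\mathfrak{so}(n,\C)$ with $n$ odd, or $\g_2$ with $n=7$, or $\mathfrak{sl}(2,\C)$ acting on $S^{n-1}\C^2$.
\end{thm}

\subsection{The wedge hull of a group}

By a \textit{wedge} we mean a closed convex cone in the real vector space $\Lambda V^*\otimes\C$. In particular, all real and all complex linear subspaces are wedges.

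\begin{defin}
The \textit{wedge hull} $\hat H$ of a connected algebraic group $H$ is the group of all $g\in GL^+(V)$ such that $g^*\mathcal C=\mathcal C$ for every $H$-invariant wedge $\mathcal C$.
\end{defin}

This is a closed subgroup of $GL^+(V)$ containing $H$, and we denote its Lie algebra by $\hat\h$. For $X\in\End(V)$ put $X\cdot\alpha=\frac{d}{dt}|_{t=0}\exp(tX)^*\alpha$. Let us call $(\alpha,\beta)$ a \textit{supporting pair}, if there is an $H$-invariant wedge $\mathcal C$ containing $\alpha$, and $\beta$ is a real linear functional with $\beta\geq0$ on $\mathcal C$ and $\beta(\alpha)=0$.

\begin{lem}\label{hull}~
\begin{enumerate}
\item The barycentre of a gradient measure supported in $H$ lies in $\hat H$.
\item If $\beta(X\cdot\alpha)=0$ for all supporting pairs $(\alpha,\beta)$, then $X\in\hat\h$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{ops} we have $\det A=\int\det g\,d\mu>0$, and $A^*\mathcal C\subset\mathcal C$ for every invariant wedge $\mathcal C$. The entries of $\det(g)(g^{-1})^*$ are, up to sign, minors of $g$. Hence $\det(A)(A^{-1})^*=\int\det(g)(g^{-1})^*d\mu$, and so $(A^{-1})^*\mathcal C\subset\mathcal C$ as well.

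(2) The assumption says that at each point $\alpha$ of an invariant wedge $\mathcal C$ both vectors $\pm X\cdot\alpha$ lie in the closed tangent cone of $\mathcal C$. By Nagumo's criterion, see \cite{Brezis}, the flow $\exp(tX)^*$ preserves $\mathcal C$ in both time directions.
\end{proof}

\section{Oscillations in algebraic groups}\label{proof}

\subsection{Gradient measures on connected algebraic groups}

We can now state the main result.

\begin{thm}\label{main}
Let $G\subset GL(V)$ be a connected algebraic group, and let $\mu$ be a gradient measure supported in $G$ with barycentre $A$. Then
$$A\in G\qquad\textrm{ and }\qquad\supp\mu\subset A\cdot R(G).$$
\end{thm}

The proof is divided into three steps.

\subsection*{1. Step - Irreducible groups}

In this step $n\geq2$, and $H$ is any connected algebraic group. We begin with exact solutions. Equation (\ref{eq}) cannot be differentiated for a Lipschitz map, but the inequalities which define $\hat H$ can.

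\begin{prop}\label{liouville}
Suppose that $\hat\h$ is of finite type. Then every Lipschitz map $u:V\to V$ whose differential lies almost everywhere in a compact subset of $\hat H$ is affine.
\end{prop}

\begin{proof}
The map $u$ is quasiregular and not constant. Hence it is a local homeomorphism on a connected open set $\Omega$ of full measure, and its local inverses are quasiconformal, see \cite{Rickman}. These inverses have bounded differential, so they are locally Lipschitz.

Fix $e\in V$ and set $Y=(Du)^{-1}e$. Let $v$ be a local inverse of $u$, let $\tau_t$ be the translation by $te$, and put $\psi_t=v\circ\tau_t\circ u$. Then $D\psi_t\in\hat H$ almost everywhere. For a constant form $\alpha$, the form $v^*\alpha$ is bounded and closed, so
$$\tau_t^*v^*\alpha-v^*\alpha=d\int_0^t\tau_s^*(i_ev^*\alpha)\,ds.$$
The pullback by a bi-Lipschitz map commutes with $d$ on bounded forms with bounded differential, and it is continuous in $L^1_{loc}$. Therefore, in the sense of distributions,
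$$\frac{\psi_t^*\alpha-\alpha}{t}=d\,u^*\Big(\frac1t\int_0^t\tau_s^*(i_ev^*\alpha)\,ds\Big)\longrightarrow d(i_Y\alpha)=DY\cdot\alpha\qquad\textrm{ as } t\to0.$$
If $(\alpha,\beta)$ is a supporting pair, then $\beta(\psi_t^*\alpha-\alpha)\geq0$ for both signs of $t$. Hence $\beta(DY\cdot\alpha)=0$ on $\Omega$.

By Lemma \ref{hull}, the mollifications of $Y$ have differential in $\hat\h$. They are thus polynomials of bounded degree, and so $Y$ is locally a polynomial on $\Omega$. As $\Omega$ is connected and of full measure, $Y$ agrees almost everywhere with one polynomial. Being bounded, it is constant. Since $e$ was arbitrary, $Du$ is constant.
\end{proof}

Proposition \ref{liouville} excludes oscillations of definite size on any single scale. We must also exclude that small oscillations on many scales add up.

\begin{prop}\label{rigid}
If $\hat\h$ is of finite type, then every gradient measure $\mu$ supported in $H$ is trivial.
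\end{prop}

\begin{proof}
Let $K=\supp\mu$, and let $K'$ be the set of barycentres of all gradient measures supported in $K$. It is compact, it contains $K$ and the barycentre $A$ of $\mu$, and it lies in $\hat H$ by Lemma \ref{hull}. Let $(w_k)$ be a generating sequence of $\mu$ with $|w_k|\leq M$. For a bounded function $w$ we write $w^t=e^{t\Delta}w$ for its heat extension, and $\mathcal M$ denotes the centred maximal operator.

We claim that for each $\kappa>0$ there is an $\eta>0$ with the following property. Let $w$ be a gradient on $V$ with $|w|\leq M$, and let $y$ be a point with $\mathcal M(\dist(w,K))(y)\leq\eta$. Then for every $t>0$ there is a $g\in K'$ with
\begin{equation}\label{frozen}
|w^t-g|\leq\kappa\quad\textrm{ on the ball } B(y,\kappa^{-2}\sqrt t).
\end{equation}
By translation and scaling we may take $y=0$ and $t=1$. If the claim failed, there would be counterexamples with $\eta\to0$, and a subsequence of them would converge weakly to the gradient of a Lipschitz map $u:V\to V$. Their Young measures are supported in $K$, so $Du\in K'$ almost everywhere by Theorem \ref{KP}. By Proposition \ref{liouville}, $Du$ is a constant $g\in K'$. The heat extensions at time $1$ then converge to $g$ locally uniformly, which is a contradiction.

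Choose a smooth compactly supported function $\Phi$ on $\End(V)$ which equals $\dist(\,\cdot\,,\hat H)^2$ near $K'$. For $g\in K'$ its Hessian is the nonnegative quadratic form $\Phi''(g)[Z]=2\dist(Z,g\hat\h)^2$. Since $\hat\h$ has no element of rank one, there is a $c>0$ with $\Phi''(g)[Z]\geq c|Z|^2$ for all $g\in K'$ and all $Z$ of rank one. By Plancherel's theorem,
\begin{equation}\label{korn}
\int\Phi''(g)[D\zeta]\geq c\int|D\zeta|^2\quad\textrm{ for all } g\in K',\ \zeta\in C_c^\infty(V,V).
\end{equation}

Now let $w=w_k$. Since $\Phi(A)=0$, the heat equation gives
\begin{equation}\label{heat}
\langle\Phi(w)\rangle=\int_0^\infty\sum_j\langle\Phi''(w^t)[\partial_jw^t]\rangle\,dt,\qquad
\mathcal E:=\tfrac12\langle|w-A|^2\rangle=\int_0^\infty\langle|\nabla w^t|^2\rangle\,dt.
\end{equation}
Each $\partial_jw^t$ is the gradient of a periodic map. Write $\partial_jw^t=D\zeta_j^t+l_j^t$, where $l_j^t$ contains the frequencies of length at most $\kappa/\sqrt t$ and $\zeta_j^t$ the remaining ones. By Parseval's identity,
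\begin{equation}\label{errors}
\int_0^\infty\sum_j\langle|l_j^t|^2\rangle\,dt\leq2\kappa^2\mathcal E,\qquad
\int_0^\infty\sum_j\langle|\zeta_j^t|^2\rangle\,\frac{dt}{t}\leq\kappa^{-2}\mathcal E.
\end{equation}
Let $\varphi=\varphi_{y,t}$ be a fixed bump function, translated and scaled so that it is supported in $B(y,\kappa^{-2}\sqrt t)$ and $\int\varphi^2=1$. Then $\int|\nabla\varphi|^2\leq C\kappa^4/t$. Here and below, $C$ is independent of $\kappa$ and $k$.

Let $\mathcal B_k$ be the set where $\mathcal M(\dist(w,K))>\eta$. For $y\notin\mathcal B_k$ we freeze the coefficients by (\ref{frozen}) and apply (\ref{korn}) to $\varphi\zeta_j^t$. Since $\varphi\,\partial_jw^t=D(\varphi\zeta_j^t)-\zeta_j^t\otimes d\varphi+\varphi l_j^t$, this yields
\begin{align*}
\sum_j\int\varphi^2\,\Phi''(w^t)[\partial_jw^t]\geq{}&\Big(\frac c4-C\kappa\Big)\int\varphi^2|\nabla w^t|^2\\
&-C\sum_j\int\big(\varphi^2|l_j^t|^2+|\nabla\varphi|^2|\zeta_j^t|^2\big).
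\end{align*}
For $y\in\mathcal B_k$ the left hand side is at least $-C\int\varphi^2|\nabla w^t|^2$.

We average over $y$ and integrate over $t$. The square function $S=(\int_0^\infty|\nabla w^t|^2dt)^{1/2}$ satisfies $\langle S^4\rangle\leq CM^4$ by the Littlewood--Paley inequality \cite{Stein}. So the loss caused by the points $y\in\mathcal B_k$ is at most
$$C\langle S^2\,\mathcal M(1_{\mathcal B_k})\rangle\leq C\langle1_{\mathcal B_k}\rangle^{1/2}.$$
Together with (\ref{heat}) and (\ref{errors}) we obtain, for $\kappa\leq1$,
$$\langle\Phi(w_k)\rangle\geq\Big(\frac c4-C\kappa\Big)\mathcal E-C\langle1_{\mathcal B_k}\rangle^{1/2}.$$
Fix $\kappa$ so small that the bracket is positive. As $k\to\infty$, the left hand side tends to $\int\Phi\,d\mu=0$, and $\langle1_{\mathcal B_k}\rangle\to0$ by the maximal inequality. Hence $\int|g-A|^2d\mu=0$.
\end{proof}

\begin{prop}\label{irred}
Suppose that $H$ acts irreducibly on $V$ and supports a nontrivial gradient measure. Then $\h$ is $\mathfrak{gl}(V)$, $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or $\mathfrak{csp}(V)$.
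\end{prop}

\begin{proof}
By Lemma \ref{wave} the linear span of $H$ contains an element of rank one. The commutant of $H$ is a division algebra which preserves the image of this element, so it equals $\R$. Hence $V$ is absolutely irreducible, and $\h$ is the sum of a semisimple algebra $\h'$ and possibly the scalars.

By Proposition \ref{rigid} and Theorem \ref{Cartan}, $\hat\h$ is one of the four algebras in the statement. Let $S$ be the corresponding group $SL(V)$ or $Sp(V)$. Then every $H$-invariant wedge is $S$-invariant. In particular, $\h'$ acts irreducibly on each $\Lambda^pV^*\otimes\C$ if $S=SL(V)$, and on its primitive part for $p\leq n/2$ if $S=Sp(V)$. A Borel subalgebra $\fb$ of $\h'\otimes\C$ fixes only one line in an irreducible module. So $V^*\otimes\C$ has only one $\fb$-invariant subspace of dimension $p$, respectively only one isotropic such subspace.

Choose a complete $\fb$-invariant flag $(W_p)$ in $V^*\otimes\C$, with $W_p^\perp=W_{n-p}$ if $S=Sp(V)$. Let $0<p<n$, and $p\leq n/2$ in the symplectic case. If the nilradical of $\fb$ acted trivially on $W_{p+1}/W_{p-1}$, then $\fb$ would act diagonalisably there. We would find a second invariant subspace of dimension $p$, which is isotropic in the symplectic case. So the nilradical acts nontrivially on these quotients, and by duality this holds for all $0<p<n$. A generic element of the nilradical therefore has a single Jordan block, and Theorem \ref{Katz} applies.

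If $\h'\otimes\C$ is $\mathfrak{sl}(n,\C)$ or $\mathfrak{sp}(n,\C)$, we are done. In the remaining cases we exhibit an $H$-invariant wedge which is not $S$-invariant.

Let $n$ be odd. Then $S=SL(V)$, and $H$ preserves a quadratic form of some signature $(p,n-p)$ up to positive factors. If the form is definite, take
$$\{a+\alpha+b\,\textrm{vol}\in\Lambda^0V^*\oplus\Lambda^1V^*\oplus\Lambda^nV^*: a,b\geq0,\ |\alpha|\leq a^{1-1/n}b^{1/n}\}.$$
Otherwise choose an orthogonal splitting $V=V_+\oplus V_-$ into definite subspaces, and let $\alpha$ be the volume form of $V_+$, extended by zero on $V_-$. For $g\in H$ the subspace $gV_+$ is transversal to $V_-$. As $H$ is connected, $g^*\alpha$ is positive on $V_+$. So the wedge generated by the $H$-orbit of $\alpha$ does not contain $-\alpha$, although $-\alpha$ lies in the $S$-orbit of $\alpha$.

Let $n\geq4$ be even. Then $\h'=\mathfrak{sl}(2,\R)$ acts on $V=S^{n-1}\R^2$ and preserves a symplectic form, so $S=Sp(V)$. The primitive part of $\Lambda^2V^*$ has $n/2-1$ irreducible summands, which forces $n=4$. It is then the space of binary quartics, and we take the cone of nonnegative quartics. This cone contains no line. On the other hand, $S$ acts on this space as $SO_0(2,3)$, and so it moves every vector to its negative.
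\end{proof}

\subsection*{2. Step - The Levi factor of a minimal group}

Let now $G$ and $\mu$ be as in Theorem \ref{main}. Multiplying from the left by an element of $G$, we may assume that $1\in\supp\mu$. Among the connected algebraic subgroups of $G$ which contain $\supp\mu$, let $H$ be one of least dimension. It suffices to prove that
\begin{equation}\label{goal}
H=R(H)\qquad\textrm{ and }\qquad A\in H.
\end{equation}
Write $H=L\ltimes\exp(\fu)$ and $V=E_1\oplus...\oplus E_m$ as in Section \ref{groups}, and let $L_i$ be the image of $L$ in $GL^+(E_i)$. By Lemma \ref{ops} the image $\mu_L$ of $\mu$ in $L$ is a gradient measure, and so is the joint distribution of any set of its blocks. By the choice of $H$, no proper connected algebraic subgroup of $L$ contains $\supp\mu_L$. Let $I$ be the set of those $i$ for which the $i$-th block is not constant on $\supp\mu_L$.

\begin{prop}\label{levi}
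We have $L=\prod_{i\in I}L_i$, and for $i\in I$ the group $L_i$ is $GL^+(E_i)$, $SL(E_i)$ or $Sp(E_i)$.
\end{prop}

\begin{proof}
Let $i\in I$. If $\dim E_i=1$, then $L_i=GL^+(E_i)$, and we put $S_i=\{1\}$. Otherwise Proposition \ref{irred} shows that the derived group $S_i$ of $L_i$ is $SL(E_i)$ or $Sp(E_i)$. Let $\s$ be the unique simple ideal of the reductive algebra $\fl$ which acts nontrivially on $E_i$. We claim that it acts trivially on $E_j$ for all $j\neq i$.

Suppose it does not. If $j\notin I$, then $\supp\mu_L$ lies in the kernel of $L\to L_j$. This is a normal subgroup whose Lie algebra meets $\s$ trivially. So it centralises $\s$ and acts on $E_i$ by scalars. By Lemma \ref{wave} this contradicts $i\in I$. If $j\in I$, then $\s$ acts on $E_j$ as $\mathfrak{sl}(E_j)$ or $\mathfrak{sp}(E_j)$. So $E_j$ is isomorphic to $E_i$ or to $E_i^*$ as an $\s$-module. The connected subgroup corresponding to the complementary ideal acts on $E_i$ and on $E_j$ by positive scalars. Lemma \ref{link} then again contradicts $i\in I$. This proves the claim, and hence $\prod_{i\in I}S_i\subset L$.

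Suppose that $L_i$ preserves a symplectic form $\omega$ up to a factor $\lambda$, and that $\dim E_i\geq4$. Lemma \ref{ops}, applied to $\omega$ and to $\omega\wedge\omega$, gives $\int\lambda^2d\mu_L=(\int\lambda\,d\mu_L)^2$. So $\lambda$ is constant on $\supp\mu_L$, and the same holds for the determinant $d_i$ of the $i$-th block. Let $I'\subset I$ be the set of those $i$ for which $d_i$ is not constant on $\supp\mu_L$. We have just seen that $L_i=GL^+(E_i)$ for $i\in I'$.

Consider the subgroup $L'\subset L$ of all elements which act trivially on $E_j$ for $j\notin I$ and satisfy $d_i=1$ for $i\notin I'$. It contains $\supp\mu_L$ and $\prod S_i$, and it has finitely many components. The determinants embed $L'/\prod S_i$ into the vector group $\R_{>0}^{I'}$. Hence $L'$ is connected, and so $L'=L$. If the image of $L$ in $\R_{>0}^{I'}$ were a proper subgroup, there would be a nontrivial relation $\prod_{i\in I'}d_i^{\,a_i}=1$ on $L$. This is excluded by Lemma \ref{dets}.
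\end{proof}

\subsection*{3. Step - The unipotent radical of a minimal group}

Let $V_0$ be the sum of the $E_j$ with $j\notin I$, so that $V=V_0\oplus\bigoplus_{i\in I}E_i$. From now on $i$ and $j$ range over $I$. We write
$$g_{00}\in\End(V_0),\quad g_{i0}\in\Hom(V_0,E_i),\quad g_{0i}\in\Hom(E_i,V_0),\quad g_{ij}\in\Hom(E_j,E_i)$$
for the blocks of an endomorphism $g$. We call $i$ \textit{symplectic}, if $L_i=Sp(E_i,\omega_i)$. This includes the case $L_i=SL(2,\R)$. These are exactly the indices for which $E_i\cong E_i^*$ as $L$-modules.

By Proposition \ref{levi}, the $L$-module $\fu$ decomposes as
\begin{equation}\label{decomp}
\fu=\fu_0\oplus\fu',\qquad\fu'=\bigoplus_iP_i\oplus\bigoplus_{i\succ j}\Hom(E_j,E_i),
\end{equation}
where $\fu_0\subset\End(V_0)$ and $P_i\subset(E_i\otimes V_0^*)\oplus(V_0\otimes E_i^*)$. Here $i\succ j$ means that the irreducible module $\Hom(E_j,E_i)$ is contained in $\fu$. Since $\fu$ is a strictly triangular Lie algebra, $\succ$ is a strict partial order.

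If $i$ is not symplectic, then $P_i=(E_i\otimes U_i)\oplus(Z_i\otimes E_i^*)$ for subspaces $U_i\subset V_0^*$ and $Z_i\subset V_0$. We put $U_i^0=U_i$ and $Z_i^0=Z_i$ in this case. If $i$ is symplectic, there is a subspace $C_i\subset V_0^*\oplus V_0$ such that $P_i$ is spanned by the elements
$$e\otimes\tau+z\otimes\omega_i(e,\cdot\,),\qquad e\in E_i,\ (\tau,z)\in C_i.$$
We then let $U_i$ and $Z_i$ be the projections of $C_i$ to $V_0^*$ and $V_0$, and we put $U_i^0=C_i\cap V_0^*$ and $Z_i^0=C_i\cap V_0$. Thus $C_i$ defines an isomorphism $c_i:U_i/U_i^0\to Z_i/Z_i^0$.

\begin{lem}\label{structure}~
\begin{enumerate}
\item If $U_i(Z_j)\neq0$, then $i\succ j$. In particular, $U_i(Z_i)=0$.
\item If $i\succ j$, then $U_j\subset U_i^0$ and $Z_i\subset Z_j^0$.
\item For $X\in\fu_0$ we have $XZ_i\subset Z_i^0$ and $U_i\circ X\subset U_i^0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $U_i(Z_j)\neq0$, there are $X\in P_i$ and $X'\in P_j$ with $X_{i0}X'_{0j}\neq0$. For $i=j$ this would be a diagonal block of the strictly triangular matrix $XX'$. For $i\neq j$ it is the $(i,j)$ block of $[X,X']\in\fu$.

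(2) Let $Y\in\Hom(E_j,E_i)$. We have $[Y,X]=YX_{j0}$ for $X\in P_j$, and $[X,Y]=X_{0i}Y$ for $X\in P_i$. So $E_i\otimes U_j$ and $Z_i\otimes E_j^*$ are contained in $\fu$.

(3) Since $[\fu_0,P_i]\subset P_i$, the algebra $\fu_0$ preserves $U_i$, $U_i^0$, $Z_i$ and $Z_i^0$. So we may assume that $i$ is symplectic, and then $c_i$ is $\fu_0$-equivariant. Put
$$\tilde Z=Z_i\oplus\bigoplus_{j\succ i}E_j\subset V,\qquad\tilde U=U_i\oplus\bigoplus_{j\prec i}E_j^*\subset V^*,$$
and define $\tilde Z^0$ and $\tilde U^0$ in the same way from $Z_i^0$ and $U_i^0$. By (1) and (2), the spaces $\fl$ and $\fu'$ map $\tilde Z$ into $\tilde Z^0$ and $\tilde U$ into $\tilde U^0$, and $\tilde U$ annihilates $\tilde Z$. Hence
$$V\supset\ker\tilde U^0\supset\ker\tilde U\supset\tilde Z\supset\tilde Z^0$$
is an $H$-invariant flag. By means of $c_i$, its factors $\ker\tilde U^0/\ker\tilde U$ and $\tilde Z/\tilde Z^0$ are dual $H$-modules, and $H$ acts on them unipotently.

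If their dimension is at most one, the action is trivial. Otherwise Lemmas \ref{ops} and \ref{link} show that $\supp\mu$ lies in the kernel of this action. The kernel is connected, because the image of $H$ is unipotent and thus simply connected. By minimality it equals $H$, which proves (3).
\end{proof}

Let $\fa\subset\End(V_0)$ be the associative algebra, without unit, generated by $\fu_0$ and the spaces $Z_i\otimes U_i$. It is strictly triangular. By (1) and (2) of Lemma \ref{structure}, assertion (3) holds also for $X\in Z_j\otimes U_j$, and hence for all $X\in\fa$.

Put $\fq=\sum_i[P_i,P_i]\subset\fu_0$. If $i$ is not symplectic, then $[P_i,P_i]=Z_i\otimes U_i$. If $i$ is symplectic, then $[P_i,P_i]$ is spanned by the elements $z\otimes\tau'+z'\otimes\tau$ with $(\tau,z),(\tau',z')\in C_i$. In both cases $\fq$ contains $Z_i^0\otimes U_i+Z_i\otimes U_i^0$. Therefore
\begin{equation}\label{ideal}
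\fa\,(Z_i\otimes U_i)+(Z_i\otimes U_i)\,\fa\subset\fq,
\end{equation}
and in particular $\fq$ is a two-sided ideal of $\fa$. For symplectic $i$ we get a well defined linear map
$$\gamma_i:U_i\otimes U_i\to\fa/\fq,\qquad\gamma_i(\tau\otimes\tau')=c_i(\tau)\otimes\tau'.$$
It vanishes on symmetric tensors and on $U_i^0\otimes U_i+U_i\otimes U_i^0$.

Now let $H^+$ be the set of all $g\in\End(V)$ such that
\begin{itemize}
\item $g_{ii}\in L_i$, and $g_{ij}=0$ unless $i=j$ or $i\succ j$,
\item $g_{00}\in1+\fa$, $g_{i0}\in E_i\otimes U_i$ and $g_{0i}\in Z_i\otimes E_i^*$,
\item for symplectic $i$ and all $e\in E_i$,
\begin{equation}\label{ham}
g_{0i}e\equiv c_i\big(\omega_i(g_{i0}\,\cdot\,,g_{ii}e)\big)\mod Z_i^0.
\end{equation}
\end{itemize}
For $g\in H^+$ and symplectic $i$, set $\Omega_i(g)=\omega_i(g_{i0}\,\cdot\,,g_{i0}\,\cdot\,)\in\Lambda^2U_i\subset U_i\otimes U_i$. Define
\begin{equation}\label{pi}
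\pi(g)=g_{00}-\frac12\sum_{i\textrm{ symplectic}}\gamma_i(\Omega_i(g))\ \in\ 1+\fa/\fq.
\end{equation}

\begin{lem}\label{plus}
The set $H^+$ is a connected algebraic group with Lie algebra $\fl\oplus\fu'\oplus\fa$, and so it contains $H$. The map $\pi$ is a homomorphism. Its differential vanishes on $\fl\oplus\fu'$ and is the quotient map on $\fa$.
\end{lem}

\begin{proof}
Let $g,h\in H^+$. By Lemma \ref{structure} we have $(gh)_{ii}=g_{ii}h_{ii}$, and $(gh)_{ij}=0$ unless $i=j$ or $i\succ j$. The same lemma gives
\begin{align*}
(gh)_{i0}&\equiv g_{i0}+g_{ii}h_{i0}\mod E_i\otimes U_i^0,\\
(gh)_{0i}&\equiv h_{0i}+g_{0i}h_{ii}\mod Z_i^0\otimes E_i^*,\\
(gh)_{00}&=g_{00}h_{00}+\textstyle\sum_ig_{0i}h_{i0}.
\end{align*}
For symplectic $i$ the block $g_{ii}$ preserves $\omega_i$, so (\ref{ham}) for $g$ and $h$ implies (\ref{ham}) for $gh$. Thus $H^+$ is closed under multiplication. By its definition it is a connected closed submanifold of $GL(V)$, whose tangent space at $1$ is $\fl\oplus\fu'\oplus\fa$. The corresponding left invariant vector fields are tangent to it, so it is a Lie subgroup. It is algebraic by construction.

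If $i$ is not symplectic, then $g_{0i}h_{i0}\in\fq$. If $i$ is symplectic, put $B=\omega_i(g_{i0}\,\cdot\,,g_{ii}h_{i0}\,\cdot\,)\in U_i\otimes U_i$. By (\ref{ham}) the class of $g_{0i}h_{i0}$ in $\fa/\fq$ is $\gamma_i(B)$. On the other hand,
$$\gamma_i\big(\Omega_i(gh)-\Omega_i(g)-\Omega_i(h)\big)=\gamma_i(B-B^t)=2\gamma_i(B).$$
Together with (\ref{ideal}) this gives $\pi(gh)=\pi(g)\pi(h)$. The last assertion is clear from (\ref{pi}).
\end{proof}

The point of this description is that (\ref{ham}) and (\ref{pi}) are linear in the minors of $g$.

\begin{prop}\label{final}
We have $H=R(H)$ and $A\in H$.
\end{prop}

\begin{proof}
Let $\fb_1\subset\fa/\fq$ be the linear span of $\pi(\supp\mu)-1$. We claim that it is spanned by classes of rank one elements of $\fa$.

Extend $\omega_i$ by zero to a form on $V$, so that $\Omega_i(g)$ is the restriction of $g^*\omega_i$ to $V_0$. Then $\pi(g)-1$ is a linear function of $g^*-1^*$. Since $1\in\supp\mu$, Lemma \ref{wave} shows that $\fb_1$ is spanned by the values of this linear function on waves $W$ in the span of the $g^*-1^*$, $g\in\supp\mu$. Let $\xi$ be the covector of such a wave, and let $\xi_0$ be its restriction to $V_0$. The value on $W$ has the form
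$$v\otimes\xi_0-\frac12\sum_i\gamma_i(\xi_0\otimes\tau_i-\tau_i\otimes\xi_0),$$
where $v\otimes\xi_0\in\fa$, and where $\tau_i\in V_0^*$ satisfies $\xi_0\otimes\tau_i-\tau_i\otimes\xi_0\in\Lambda^2U_i$. If this last tensor is not zero, then $\xi_0,\tau_i\in U_i$. Its contribution is then the class of $z_i\otimes\xi_0\in Z_i\otimes U_i$, where $(\tau_i,z_i)\in C_i$. So the value on $W$ is the class of $(v+\sum z_i)\otimes\xi_0\in\fa$, which proves the claim.

Let $\fb\subset\fa/\fq$ be the associative algebra generated by $\fb_1$. If $X$ and $Y$ are strictly triangular of rank one, then at least one of $XY$ and $YX$ vanishes, and the other has rank at most one. Hence $\fb$ is spanned by classes of rank one elements, and $\fb^2=[\fb,\fb]$. So the abelianisation of the unipotent group $1+\fb$ is the vector space $\fb/\fb^2$, and the image of $\pi(\supp\mu)$ spans it. It follows that $\pi(\supp\mu)$ generates a Zariski dense subgroup of $1+\fb$.

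Being a connected Lie subgroup of a unipotent group, $\pi(H)$ is Zariski closed. Therefore $1+\fb\subset\pi(H)$. Passing to Lie algebras, we see that the preimage $\tilde\fb\subset\fa$ of $\fb$ is contained in $\fu_0$. Now $\pi^{-1}(1+\fb)$ is a connected algebraic group with Lie algebra $\fl\oplus\fu'\oplus\tilde\fb\subset\h$, and it contains $\supp\mu$. By minimality,
\begin{equation}\label{H}
H=\{g\in H^+:\pi(g)\in1+\fb\}\qquad\textrm{ and }\qquad\fu_0=\tilde\fb.
\end{equation}

The Lie algebra of $R(H)$ contains $\fl$, since $\mathfrak{gl}$, $\mathfrak{sl}$ and $\mathfrak{sp}$ are spanned by elements of rank one. Being an ideal, it contains $\fu'=[\fl,\fu']$ and hence also $\fq$. By (\ref{H}), the space $\fu_0$ is spanned by $\fq$ and elements of rank one. So $H=R(H)$.

Finally, (\ref{H}) describes $H$ by affine equations in the minors of $g$ together with the inequalities $\det g_{ii}>0$. By (1) of Lemma \ref{ops}, these conditions pass from $\supp\mu$ to $A$.
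\end{proof}

This establishes (\ref{goal}), and the proof of Theorem \ref{main} is complete. In terms of sequences it reads as follows.

\begin{cor}\label{seq}
Let $G$ be a connected algebraic group, $K\subset G$ a compact subset and $\Omega\subset V$ a bounded open set. Suppose that $u_k:\Omega\to V$ are uniformly Lipschitz, that $u_k\to u$ uniformly, and that $\dist(Du_k,K)\to0$ in measure. Then $Du\in G$ almost everywhere, and
$$\dist\big(Du_k,\,Du\cdot R(G)\big)\to0\quad\textrm{ in } L^p(\Omega)\textrm{ for all } p<\infty.$$
\end{cor}

\begin{proof}
Every subsequence has a further subsequence with Young measures $\mu_x$ as in Theorem \ref{KP}, and these are supported in $K$. By Theorem \ref{main} we have $Du(x)\in G$ and $\supp\mu_x\subset Du(x)R(G)$ for almost all $x$. Now take $\Phi(x,g)=\min\{1,\dist(g,Du(x)R(G))\}$ in Theorem \ref{KP}, and use that the $Du_k$ are uniformly bounded.
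\end{proof}

\subsection{Applications to geometric structures}

Let $M$ and $N$ be smooth manifolds of dimension $n$, endowed with auxiliary Riemannian metrics. We call a sequence of locally Lipschitz maps $f_k:M\to N$ \textit{bounded}, if $|Tf_k|$ and $|(Tf_k)^{-1}|$ are essentially bounded on each compact set, uniformly in $k$. A continuous $G$-structure is a continuous reduction of the frame bundle to $G$. A linear map between tangent spaces of two such structures is \textit{adapted}, if it maps the frames of the first reduction to frames of the second.

\begin{cor}\label{Gstr}
Let $G$ be a connected algebraic group, and let $M$ and $N$ carry continuous $G$-structures. Let $(f_k)$ be a bounded sequence converging locally uniformly to $f$, and suppose that the distance of $Tf_k$ from the adapted maps tends to zero locally in measure. Then $Tf$ is adapted almost everywhere. Moreover, in adapted frames, $Tf_k$ converges to $Tf$ locally in measure modulo $R(G)$.
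\end{cor}

\begin{proof}
We work in charts and choose continuous adapted frames $e$ on $M$ and $e'$ on $N$. The Young measure $\mu_x$ of any subsequence is supported in $e'(f(x))\,G\,e(x)^{-1}$. By Lemma \ref{ops} we may apply Theorem \ref{main} to its image under $g\mapsto e'(f(x))^{-1}g\,e(x)$, and we conclude as in Corollary \ref{seq}.
\end{proof}

For maps of class $C^1$ we need neither a connected structure group nor a constant algebraic type.

\begin{cor}\label{tensor}
Let $\sigma$ be a continuous tensor field of arbitrary type on $N$. Let $(f_k)$ be a bounded sequence of $C^1$ maps converging locally uniformly to $f$, and suppose that $f_k^*\sigma$ converges locally uniformly to a tensor field $\tau$. Then $f^*\sigma=\tau$ at every point at which $f$ is differentiable.
\end{cor}

\begin{proof}
Choose charts in which the point and its image are the origin. If $r_k\to0$ slowly enough, the maps $u_k(x)=r_k^{-1}f_k(r_kx)$ converge uniformly on the unit ball to the linear map $Df(0)$. Their differentials stay in a compact subset of $GL(V)$, and $(Du_k)^*\sigma_0\to\tau_0$ uniformly. Hence $Du_k$ approaches uniformly a compact subset of $\{g\in GL(V):g^*\sigma_0=\tau_0\}$.

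This set is a finite union of cosets $g_0G$, where $G$ is the identity component of the stabiliser of $\tau_0$. Since $Du_k$ is continuous on the ball, a subsequence approaches a compact subset of a single coset $g_0G$. Corollary \ref{seq}, applied to $g_0^{-1}u_k$, gives $Df(0)\in g_0G$.
\end{proof}

\begin{ex}
Corollary \ref{tensor} applies to pseudo-Riemannian metrics, to degenerate metrics of varying rank, to fields of endomorphisms and to symmetric tensors of any degree. The same proof works for finitely many tensor fields at once. For instance, suppose that two such structures on closed manifolds can be carried arbitrarily close to each other by diffeomorphisms with a common bi-Lipschitz constant. By the Arzel\`a--Ascoli theorem they are then isomorphic, almost everywhere, by a bi-Lipschitz homeomorphism.
\end{ex}

\begin{ex}
Let $\n=\n_{-k}\oplus...\oplus\n_{-1}$ be a graded nilpotent Lie algebra generated by $\n_{-1}$, and let $G_0$ be a connected algebraic group of graded automorphisms of $\n$. Consider filtered manifolds with symbol algebra $\n$, together with a reduction of the frame bundle of $\gr(TM)$ to $G_0$. These are $G$-structures, where $G$ consists of the filtration preserving linear automorphisms of $\n$ that induce an element of $G_0$. So by Corollary \ref{Gstr} a limit of a bounded sequence of approximate isomorphisms is an isomorphism, even if the approximating maps preserve the filtration only approximately.

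Suppose in addition that the Tanaka prolongation of $(\n,\g_0)$ is finite dimensional. This is the case for the regular infinitesimal flag structures which determine parabolic geometries, see \cite{CS}. An element of rank one in $\g_0$ would vanish on $\n_{-k}\oplus...\oplus\n_{-2}$ and make the prolongation infinite dimensional, see \cite{Tanaka}. Hence $R(G)$ acts trivially on the associated graded space, and the graded parts of the $Tf_k$ converge to $\gr(Tf)$ locally in measure.
\end{ex}

\subsection{The role of the hypotheses}

\begin{rem}
The group $R(G)$ in Theorem \ref{main} cannot be replaced by a smaller subgroup. If $X\in\g$ has rank one, then $1+tX\in G$ for small $|t|$. The measure $\frac12(\delta_1+\delta_{1+tX})$ is a gradient measure, generated by maps which are piecewise affine on parallel slabs. Its support shows that any subgroup for which the theorem holds must contain $1+tX$.
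\end{rem}

\begin{rem}
Algebraicity is needed. The block diagonal $3\times3$ matrices with blocks $e^t$ and the rotation by the angle $t$, $t\in\R$, form a closed connected group whose Lie algebra has no element of rank one. It contains $1$ and $\textrm{diag}(e^{2\pi},1,1)$. These differ by a matrix of rank one, and their midpoint is not in the group.

Connectedness is needed as well, as the identity and a reflection in $O(n)$ show. Even within $SL(2,\R)$ disconnected groups behave differently: by \cite{KMSX} there are area preserving bi-Lipschitz maps whose differential is almost everywhere diagonal or antidiagonal, but which do not preserve the product structure of the plane.
\end{rem}

\begin{rem}
The bound on the differentials enters in each step of the proof. For exact smooth automorphisms one may ask whether it can be dropped, as it can for the structures treated in \cite{Eliashberg,Gromov,MS,Joks,FM}. We do not know whether this is so for every tensor field.
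\end{rem}

\end{document}
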